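\documentclass[a4paper,12pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem*{prop}{Proposition}
\newtheorem*{cor}{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\OS}{\mathcal O_S}
\newcommand{\bd}{\mathbf d}
\newcommand{\bn}{\mathbf n}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\begin{center}
{\Large\bf On invariant measures of multiplicative semigroups\\[1mm]
with four generators}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip\noindent
{\bf Abstract:} Consider the probability measures on the circle that are
invariant under multiplication by four multiplicatively independent integers,
for instance $2,3,5,7$. We prove, with no entropy assumption, that their mass
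in a small punctured neighbourhood of $0$ is uniformly small. In particular,
limits of long periodic orbits have no atoms. The same holds for hyperbolic
actions of rank four by units of a number field on tori and solenoids. We also
show that five pairwise coprime integers generate a Kazhdan set. The best
previous results, due to Kadyrov, required five multipliers and six primes,
respectively. The improvement comes from a power saving in the number of
blocks of variables needed in the Faltings--W\"ustholz method.

\section{Introduction}

Fix multiplicatively independent integers $q_1,\dots,q_r\ge2$ and list the
semigroup they generate as $n_1<n_2<\cdots$. When the $q_i$ are pairwise
coprime, $(n_j)$ is a Hardy--Littlewood--P\'olya sequence. A Borel probability
measure on $\T=\R/\Z$ will be called invariant if it is preserved by each map
$x\mapsto q_ix$. For $r\ge2$, Furstenberg \cite{fu} proved that $(n_jx)$ is
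dense for every irrational $x$, and his measure conjecture predicts that
Lebesgue measure is the only invariant measure without atoms. Rudolph
\cite{ru} and Johnson \cite{jo} confirmed this for ergodic measures of
positive entropy. Einsiedler and Fish \cite{ef} removed the entropy hypothesis
for semigroups with at least $X^{\alpha}$ elements up to $X$, a condition that
no finitely generated semigroup satisfies.

Without entropy it is already hard to decide whether an invariant measure with
no atom at $0$ can lie almost entirely near $0$. Write $\|x\|$ for the distance
from $x$ to the nearest integer and put
$$
\omega(\varepsilon)=\sup\big\{\mu\{x:0<\|x\|\le\varepsilon\}:\
\mu\text{ invariant}\big\}.
$$
For $r=1$ the orbits of the points $1/(q_1^N-1)$ show that
$\omega(\varepsilon)=1$ for all $\varepsilon>0$. A related question concerns
arbitrary measures. A set $\Lambda\subset\Z$ is a Kazhdan set if
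$\sup_{n\in\Lambda}\int\|nx\|^2\,d\mu$ is bounded away from zero over all
probability measures with $\mu\{0\}=0$. Badea and Grivaux \cite{bg} constructed
continuous measures with $\inf_j|\hat\mu(n_j)|>0$, and asked whether
$\{2^a3^b\}$ is a Kazhdan set. It is also unknown whether this set forms a
rigidity sequence, that is, whether $\hat\mu(n_j)\to1$ for some continuous
$\mu$; see \cite[Questions 6.1 and 6.2]{bgm}.

Very recently Kadyrov \cite{ka} answered these questions for larger
semigroups. He proved that $\omega(\varepsilon)\to0$ if $r\ge5$, and that six
distinct primes generate a Kazhdan set (which even contains a lacunary Kazhdan
set). His arithmetic input is that a number can have much more than $M$ good
approximations by $S$-integers, in a range of relative size $M$, at only
$O(M^3\log M)$ dyadic scales. This bound is summed against $M^{1-r}$ over dyadic
$M$, and the sum diverges for $r=4$. We lower the exponent $3$, and thereby
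settle the case of four multipliers.

\begin{thm}\label{th1}
If $r\ge4$, then $\omega(\varepsilon)\to0$ as $\varepsilon\to0$.
\end{thm}

If $\mu$ is invariant, then so is the law of the difference of two independent
samples from $\mu$. Hence
$\mu(I)^2\le\sum_x\mu\{x\}^2+\omega(|I|)$ for every arc $I$. It follows that for
$r\ge4$ the invariant measures without atoms form a compact set, and that weak
limits of uniform invariant measures on finite sets of growing size have no
atoms.

\begin{thm}\label{th2}
Let $r\ge5$ and let the $q_i$ be pairwise coprime. There is $\kappa>0$ such that
every probability measure $\mu$ on $\T$ satisfies
$$
\limsup_{j\to\infty}\int\|n_jx\|^2\,d\mu(x)\ge\kappa\,(1-\mu\{0\}).
$$
Thus $\{n_j\}$ is a Kazhdan set and $(n_j)$ is not a rigidity sequence.
\end{thm}

The argument is not confined to the circle. Let $K$ be a number field, $S$ a
finite set of places containing the infinite ones, $\OS$ the ring of
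$S$-integers and $K_S=\prod_{v\in S}K_v$. The $S$-units act by automorphisms on
the compact group $K_S/\OS$.

\begin{thm}\label{th3}
Let $q_1,\dots,q_r$, $r\ge4$, be multiplicatively independent $S$-units such
that for each $v\in S$ some $|q_i|_v$ differs from $1$. For every
$\varepsilon>0$ there is a neighbourhood $U$ of $0$ in $K_S/\OS$ such that
$\mu(U\setminus\{0\})\le\varepsilon$ for all probability measures $\mu$
invariant under the $q_i$.
\end{thm}

This applies, for example, to the units of a totally real quintic field acting
on $\T^5$. We also obtain a result on digits. For products of powers of four
integers, more detailed information is given in \cite[Theorem 1.6]{ka}.

\begin{cor}
The mean number of nonzero binary digits of $3^a5^b7^c$, over $0\le a,b,c<N$,
has exact order $N$.
\end{cor}

We follow the plan of \cite{ka}. The counting of exceptional scales, its
application to a box of exponents, and the omission of one generator at a time
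in Theorem \ref{th2} come from that paper. An affine rank argument, an adapted
product theorem and a comparison of spaces defined by vanishing derivatives
appear there too; the underlying method is that of Faltings \cite{fa}, Faltings
and W\"ustholz \cite{fw} and Evertse \cite{ev}. We prove the versions that we
need.

The new ingredients are in Lemmas \ref{select} and \ref{lln}. The weights in our
problem have size $M$, while their sum over the places has mean of order $1$.
The usual law of large numbers therefore needs $M^2$ blocks of variables, and
each block uses up $M\log M$ scales. We choose a basis on which the weights at
the different places nearly cancel, and apply the law of large numbers only to
the nonnegative corrections to these weights. Then $M^{2-\delta}$ blocks
suffice, for some $\delta>0$.

The results are ineffective. Theorem \ref{th1} for $r=2,3$ and Theorem
\ref{th2} for $r=2,3,4$, including the original question on $\{2^a3^b\}$, remain
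open.

\section{A bound for the number of exceptional scales}

Let $s=|S|$. Absolute values are normalized so that the product formula holds
and $h(x)=\sum_v\log\max_j|x_j|_v$ is the absolute logarithmic height. The height
of a polynomial is that of its coefficient vector. Unless stated otherwise,
vector spaces and varieties are over $\overline\Q$, implied constants in this
section depend only on $s$, and $M$ is an integer that is large in terms of $s$.

A number $L\in\{1,2,4,\dots\}$ is called {\it $M$-exceptional} if there are a
set $A^*\subset\OS$ with $5sM$ elements and vectors $\lambda_a\in[-M,M]^S$,
$a\in A^*$, such that
\begin{equation}\label{exc}
\sum_{v\in S}\lambda_{a,v}=1,\qquad
|a-b|_v\le2\exp\big(-L\min(\lambda_{a,v},\lambda_{b,v})\big)
\quad(a,b\in A^*,\ v\in S).
\end{equation}

\begin{prop}
For $M\ge M_0(s)$ there are $O(M^{3-\theta})$ $M$-exceptional numbers, where
$\theta=1/(4s+9)$.
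\end{prop}

A {\it weight function} on a finite-dimensional space $E$ is a map
$w:E\to\R\cup\{\infty\}$ such that
$w(\sum c_je_j)=\min\{w(e_j):c_j\ne0\}$ for some basis $(e_j)$ with finite
weights. Such a basis is called adapted. Giving $w$ is the same as giving the
filtration by the subspaces $\{w\ge t\}$. The degree $\deg w$ is the sum of the
weights of an adapted basis; the sum for any other basis is at most $\deg w$.
Any two weight functions have a common adapted basis. Weight functions pass to
quotients (take the largest weight of a lift), and to tensor products and
symmetric powers (multiply adapted bases and add the weights). If $E\ne0$ carries
finitely many weight functions, its {\it slope} is the sum of their degrees
divided by $\dim E$.

Faltings and W\"ustholz \cite[Theorem 4.1]{fw} proved that tensor products of
semistable spaces of this kind are semistable; see also \cite{to}. Applied to the
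graded pieces of the Harder--Narasimhan filtration, their theorem gives

\begin{lem}\label{tensor}
If every nonzero quotient of $E$ has slope at least $\gamma$, then every nonzero
quotient of $\Sym^dE$ has slope at least $d\gamma$.
\end{lem}

Put
$$
\beta=M^{1/(2s+4)},\qquad R=M/\beta .
$$
Given $A^*$ as in (\ref{exc}), define a distance on it by
\begin{equation}\label{dist}
\delta(a,b)=\frac12\sum_v|\lambda_{a,v}-\lambda_{b,v}|
=1-\sum_v\min(\lambda_{a,v},\lambda_{b,v})\le sM .
\end{equation}
For $A\subset A^*$ let $E$ be the space spanned by the {\it differences}
$X_a-X_b$, $a,b\in A$, where the $X_a$ are indeterminates. Define $w_v$ by
letting $\{w_v\ge t\}$ be spanned by the differences with
$\min(\lambda_{a,v},\lambda_{b,v})\ge t$. If $b$ maximizes $\lambda_{b,v}$ on
$A$, the forms $X_a-X_b$, $a\ne b$, are an adapted basis. A difference is
{\it short} if $\delta(a,b)\le R$, and {\it long} otherwise. Let $G$ be the span
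of the short differences, and let $w_*$ be $0$ on $G\setminus\{0\}$ and $-\beta$
outside $G$.

\begin{lem}\label{select}
There is $A\subset A^*$ with $|A|\ge2$ such that every nonzero quotient of $E$
has slope at least $1/2$ for the $s+1$ weight functions $w_v$ $(v\in S)$ and
$w_*$.
\end{lem}

\begin{proof}
For nonempty $A\subset A^*$ let $t(A)=\sum_v\max_{a\in A}\lambda_{a,v}-1$, and
let $\nu(A)$ be the least number of sets of diameter at most $R$ that cover $A$.
Both functions increase with $A$, and
$$
\operatorname{diam}A\le t(A)\le sM,\qquad \nu(A)\le V:=(2s\beta)^s .
$$
Put $W=3\beta V$. By the choice of $\beta$, for large $M$ we have
\begin{equation}\label{small}
W\le R,\qquad WV\le \frac{R^2}{2sM}\le M .
\end{equation}
The function
$$
\psi(A)=|A|-1-2t(A)-\frac{t(A)^2}{sM}-W(\nu(A)-1)
$$
vanishes on singletons, and $\psi(A^*)\ge5sM-1-3sM-M>0$. Choose $A$ minimal under
inclusion with $\psi(A)>0$.

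Consider a partition of $A$ into nonempty sets $A_0,\dots,A_n$, $n\ge1$. Call it
separated if it refines a division of $A$ into two nonempty sets at distance
greater than $R$. Write $t=t(A)$, $t_j=t(A_j)$ and $D=\sum_jt_j-t$. We claim that
\begin{equation}\label{part}
D\ge-\frac n2,\qquad\text{and}\qquad
D\ge\frac W3-\frac n2\quad\text{if the partition is separated.}
\end{equation}
We may assume that $D\le W/3\le R/2$ and that $t_0$ is the largest of the $t_j$.
The inequality $\psi(A)>\sum_j\psi(A_j)$ can be rewritten as
$$
n+\Big(2+\frac t{sM}\Big)D>W\big(\nu(A)-\nu(A_0)\big)
+\sum_{j=0}^n\frac{t_j(t-t_j)}{sM}-W\sum_{j=1}^n\big(\nu(A_j)-1\big).
$$
If $j\ge1$ and $\nu(A_j)>1$, then $t_0\ge t_j>R$ and $t-t_j\ge t_0-D\ge R/2$.
By (\ref{small}), the last two terms on the right therefore have a nonnegative
total. Moreover $\nu(A)-\nu(A_0)\ge0$, and this difference is at least $1$ for a
separated partition. Since $2\le2+t/(sM)\le3$, we obtain (\ref{part}).

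Now let $\bar E$ be a quotient of $E$ of dimension $n\ge1$, and let $\bar G$ be
the image of $G$. Fix $a_*\in A$ and let $p_a$ be the image of $X_a-X_{a_*}$.
Choose subspaces $0=E_0\subset\dots\subset E_n=\bar E$ with $\dim E_j=j$, each
spanned by some of the $p_a$. Let $A_j$ consist of those $a$ for which $E_j$ is
the first subspace containing $p_a$. Any choice of one point from each $A_j$
gives an affine basis of $\bar E$. For a fixed $v$, choose the points with the
largest $\lambda_{a,v}$, and subtract the highest of them from the others. This
shows that on $\bar E$
$$
\deg w_v\ge\sum_{j=0}^n\max_{a\in A_j}\lambda_{a,v}-\max_{a\in A}\lambda_{a,v},
\qquad\text{so}\qquad \sum_v\deg w_v\ge n+D .
$$
If $\bar G=\bar E$, then $\deg w_*=0$ and the first part of (\ref{part}) finishes
the proof. Otherwise $A'=\{a:p_a\in\bar G\}$ is a nonempty proper subset of $A$,
at distance greater than $R$ from its complement. In this case let the chain
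$(E_j)$ pass through the span of the $p_a$, $a\in A'$. The partition is then
separated, and $\deg w_*\ge-\beta\dim(E/G)\ge-\beta V=-W/3$. The second part of
(\ref{part}) gives total degree at least $n/2$.
\end{proof}

We next need a form of the product theorem. The essential minimum $e(Y)$ of an
irreducible $Y\subset\PP^k$ is the infimum of the numbers $t$ such that the
points of height at most $t$ are Zariski dense in $Y$. Note that $e(\PP^k)=0$.
For irreducible $Y\subset\PP^{k_1}\times\dots\times\PP^{k_m}$ and
$\bd=(d_1,\dots,d_m)$, let $e_\bd(Y)$ be the essential minimum of
$\sum d_ih(y_i)$. Let $\deg_\bd Y$ and $h_\bd(Y)$ be the degree and the
(unnormalized) height with respect to $\mathcal O(\bd)$ with its canonical
metric, extended linearly to cycles. Zhang's theorem on successive minima
\cite[Theorem 1.10]{zh} gives
\begin{equation}\label{zhang}
0\le e_\bd(Y)\le h_\bd(Y)/\deg_\bd Y\le(\dim Y+1)\,e_\bd(Y).
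\end{equation}
If $\dim Y\ge1$ and a form $F$ of multidegree $\bd$ with $N$ terms does not
vanish on $Y$, then the cycle $Y\cdot F$ has the same degree as $Y$, and the
arithmetic B\'ezout inequality (see \cite{bgs,zh}) states that
\begin{equation}\label{bez}
h_\bd(Y\cdot F)\le h_\bd(Y)+(h(F)+\log N)\deg_\bd Y .
\end{equation}
We write $\partial^\alpha$ for divided partial derivatives, and $|\alpha_i|$ for
the order of $\partial^\alpha$ in the $i$th block of variables. Constants in
terms $O(\log d)$ may depend on all data except $d$.

\begin{lem}\label{zero}
Let $k,m\ge1$ and $B\ge11mk$ be integers. Let $L_1,\dots,L_m$ be powers of $2$
with $L_{i+1}\ge B^{18k}L_i$, and let $x\in\prod_i\PP^{k_i}(\overline\Q)$, where
$k_i\le k$. There is a product $Z=Z_1\times\dots\times Z_m$ of irreducible
subvarieties, containing $x$, such that
$$
\eta=\eta(Z):=\max_i\frac{1+e(Z_i)}{L_i}\le\frac{2B^{5mk}}{L_1}
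$$
and the following holds for all large multiples $d$ of $BL_m$, with
$d_i=d/L_i$. If $F$ is multihomogeneous of degree at most $d_i$ in the $i$th
block, $h(F)\le Bd\eta$, and $\partial^\alpha F(x)=0$ whenever
$|\alpha_i|\le mkd_i/B$ for all $i$, then $F$ vanishes on $Z$.
\end{lem}

\begin{proof}
For products $Z$ containing $x$ put
$$
\Phi(Z)=\eta(Z)\prod_iB^{5\dim Z_i}\deg Z_i\ge1/L_1,
$$
and choose $Z$ with $\Phi(Z)\le2\inf\Phi$. Comparison with the whole space gives
the bound for $\eta$. Replacing just $Z_i$ by $\PP^{k_i}$ shows that
$\deg Z_i\le2B^{5k}$. Write $n_i=\dim Z_i$, $n=\sum n_i$ and $t_i=d_i/B$, and
note that
\begin{equation}\label{eta}
\sum_id_i\,(1+e(Z_i))\le md\eta .
\end{equation}
Suppose that $F$ does not vanish on $Z$. We shall find a product $Z'$ containing
$x$ with $\Phi(Z')<\Phi(Z)/2$, which is impossible.

For $0\le j\le n$ let $V_j\subset Z$ be the zero set of all $\partial^\alpha F$
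with $|\alpha_i|\le jt_i$ for every $i$. These $n+1$ sets decrease, contain $x$
and have dimension less than $n$. Two consecutive ones have the same dimension
at $x$, so some $V_j$ and $V_{j+1}$ share an irreducible component $Y\ni x$. Let
$c\ge1$ be its codimension in $Z$.

Multiply the equations of $V_j$ by all monomials that bring them to multidegree
$\bd$. Starting from $Z$, intersect successively with $c$ integer combinations
$F_1,\dots,F_c$ of the resulting forms, each time keeping only the components
that contain $Y$. The intersections can be made proper, because $Y$ is a
component of $V_j$. There are never more than $\deg_\bd Z$ components to avoid,
so coefficients of polynomial size in $d$ suffice. Hence
$h(F_l)\le h(F)+\sum d_i+O(\log d)$. The final cycle is $\iota Y$ for an integer
$\iota\ge1$. By (\ref{zhang})--(\ref{eta}),
\begin{equation}\label{upper}
\Theta:=\frac{\iota\deg_\bd Y}{\deg_\bd Z}\le1,\qquad
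\Theta\,e_\bd(Y)\le(n+1)md\eta+3nBd\eta\le4B^2d\eta .
\end{equation}

Let $Y_i$, $Y_{\le i}$ and $Y_{>i}$ be the projections of $Y$ to the indicated
factors. Define $a_i$ and $b_i$ by
$$
a_1+\dots+a_i=\dim Y_{\le i},\qquad b_{i+1}+\dots+b_m=\dim Y_{>i}.
$$
Taking $a_i$ general hyperplanes in the $i$th factor, for each $i$, cuts $Y$ in a
finite number $N_a\ge1$ of points. The same is true with $b_i$ in place of
$a_i$. As the characteristic is zero, these intersections are transversal, and
they lie in any prescribed dense open subset of $Y$.

Let $y$ be a point of the second intersection. Consider the ideal of
$\mathcal O_{Z,y}$ generated by $F_1,\dots,F_c$ and, for each $i$, the $t_i$th
powers of the equations of the $b_i$ hyperplanes. Its Samuel multiplicity is the
corresponding local intersection number, namely $\iota\prod t_i^{b_i}$ (see
\cite[Sections 4.3 and 7.1]{ful}). Since $Y\subset V_{j+1}$, this ideal lies in
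$\mathfrak a=\sum_i\mathfrak m_i^{t_i}$, where $\mathfrak m_i$ is the ideal of
$y_i$ in $Z_i$. Each $\mathfrak m_i$ has a reduction with $n_i$ generators, and
their $t_i$th powers together generate a reduction of $\mathfrak a$. Thus
$\mathfrak a$ has multiplicity at least $\prod t_i^{n_i}$, and so
$\iota\ge\prod t_i^{n_i-b_i}$. We also have
$$
\deg_\bd Y\ge(n-c)!\,N_a\prod_i\frac{d_i^{a_i}}{a_i!},\qquad
\deg_\bd Z=n!\prod_i\frac{d_i^{n_i}\deg Z_i}{n_i!}.
$$
Put $g_i=\dim Y_{\le i}+\dim Y_{>i}-\dim Y\ge0$ and $g=\sum g_i$. Then
$g_0=g_m=0$ and $a_i-b_i=g_i-g_{i-1}$, whence
$$
\Theta\ge(Bn)^{-c}\,\frac{N_a}{\prod\deg Z_i}
\prod_{i<m}\Big(\frac{d_i}{d_{i+1}}\Big)^{g_i}
\ge B^{-2c+18kg}\,\frac{N_a}{\prod\deg Z_i}.
$$

If $g_i=0$, then $Y=Y_{\le i}\times Y_{>i}$. Hence $Y_i$ is a direct factor of
$Y$ for every $i$ in $I=\{i:g_{i-1}=g_i=0\}$, and $N_a\ge\prod_{i\in I}\deg Y_i$.
At most $2g$ indices lie outside $I$. With $c'=\sum_{i\in I}(n_i-\dim Y_i)$ we
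therefore have $1\le c\le c'+2kg$. Using $\deg Z_i\le2B^{5k}$ for $i\notin I$, we
get
\begin{equation}\label{lower}
\Theta\ge B^{-2c'+3g}\prod_{i\in I}\frac{\deg Y_i}{\deg Z_i}.
\end{equation}
Let $Z'$ be obtained from $Z$ by replacing $Z_i$ with $Y_i$ for $i\in I$. Since
$d_ie(Y_i)\le e_\bd(Y)$, (\ref{upper}) gives $\Theta\,\eta(Z')\le5B^2\eta$.
Together with (\ref{lower}) this yields
$$
\Phi(Z')/\Phi(Z)\le5B^{2-3c'-3g}\le5/B<1/2 .\qedhere
$$
\end{proof}

We now set
$$
k=5sM,\qquad m=\lceil M^2\beta^{-1/2}\rceil\le M^2,\qquad B=M^{4s+10},
$$
and suppose that there are $M$-exceptional numbers $L_1,\dots,L_m$ with
\begin{equation}\label{gaps}
L_1\ge2B^{5mk+1},\qquad L_{i+1}\ge B^{18k}L_i .
\end{equation}
For each $i$ let $E_i$ be the space given by Lemma \ref{select}. We use its basis
$X_a-X_{a_*}$, $a\ne a_*$, as coordinates on a projective space $\PP^{k_i}$.
Substituting $X_a=a$ gives a point $x_i$ with coordinates in $\OS$. Take $Z$,
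$\eta$, $d$ and $d_i$ from Lemma \ref{zero}, and observe that $\eta\le1/B$.

Let $Q_i(\ell)$ be the quotient of $\Sym^{d_i}E_i$ by the forms whose derivatives
of order at most $\ell$ all vanish on $Z_i$. For $d_i/M^6\le\ell\le d_i$, the
conditions at a single point show that
$$
\dim Q_i(\ell)\ge\binom{\ell+k_i}{k_i}\ge M^{-6k}\dim\Sym^{d_i}E_i .
$$
Among the numbers $jd_i/M^6$, $1\le j\le M^4$, there are thus two consecutive
ones, $\ell_i'<\ell_i$, for which the dimensions differ by a factor of at most
$M^{6k/(M^4-1)}$. Put $Q_i=Q_i(\ell_i)$, $Q=\bigotimes Q_i$ and
$Q'=\bigotimes Q_i(\ell_i')$. Then $Q'$ is a quotient of $Q$, and
\begin{equation}\label{jets}
\dim Q'\ge\tfrac12\dim Q,\qquad \ell_i\le d_i/M^2,\qquad
\ell_i-\ell_i'=d_i/M^6 .
\end{equation}
From now on the weights $w_v$, $v\in S$, of the $i$th block are multiplied by
$L_i$. They induce weight functions on $Q_i$ and $Q$, again denoted by $w_v$.

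\begin{lem}\label{lln}
There is $\tau\in\R^S$ with $\sum_v\tau_v\ge md/5$ such that the image in $Q'$ of
$$
Q_\tau=\{f\in Q:\ w_v(f)\ge\tau_v\text{ for all }v\in S\}
$$
has dimension at least $\dim Q/(4M^{4s})$.
\end{lem}

\begin{proof}
Let $\sigma_i$ be the slope of $Q_i$ for the weights $w_v$, $v\in S$, and write
the mean of $w_*$ on an adapted basis of $Q_i$ as $-\beta p_id_i$. Lemmas
\ref{tensor} and \ref{select} give
\begin{equation}\label{slope}
\sigma_i\ge d\,(1/2+\beta p_i),\qquad\text{so}\qquad
\sigma:=\sum_i\sigma_i\ge md/2 .
\end{equation}
The subspace $\{w_*\ge-\beta j\}$ of $Q_i$ is spanned by the products of $d_i$
differences with at most $j$ long factors. So $Q_i$ has a basis $\mathcal B_i$ of
products of differences with, on average, at most $p_id_i$ long factors. For
$f\in\mathcal B_i$ let $u_v(f)$ be the sum of
$L_i\min(\lambda_{a,v},\lambda_{b,v})$ over its factors $X_a-X_b$, and put
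$\chi_i(f)=d-\sum_vu_v(f)$. By (\ref{dist}) and (\ref{slope}),
$0\le\chi_i\le sMd$, and the mean of $\chi_i$ satisfies
$$
\bar\chi_i\le d(R+sMp_i)=dR(1+s\beta p_i)\le2sR\sigma_i .
$$

Extend $u_v$ to the weight function on $Q_i$ for which $\mathcal B_i$ is adapted.
Then $w_v\ge u_v$ everywhere. Choose a basis $\mathcal B_{i,v}$ adapted to both.
On this basis $\xi_{i,v}=w_v-u_v$ takes values in $[0,2Md]$, and the means
$\bar\xi_{i,v}$ satisfy
\begin{equation}\label{means}
\sigma_i=d-\bar\chi_i+\sum_v\bar\xi_{i,v}.
\end{equation}
In particular $\bar\xi_{i,v}\le\sigma_i+\bar\chi_i\le3sR\sigma_i$.

Let $\mathcal B$ and $\mathcal B_v$ be the product bases of $Q$, with the uniform
probability, and extend $u_v$ to $Q$ as a tensor product. Each of
$\chi=\sum_i\chi_i$ on $\mathcal B$ and $\xi_v=\sum_i\xi_{i,v}$ on $\mathcal B_v$
is a sum of independent variables with values in $[0,2sMd]$. Its mean is at most
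$3sR\sigma$, so its variance is $O(MRd\sigma)$. Put $\Delta=\sigma/(2s+2)$. By
Bernstein's inequality, each of these sums deviates from its mean by more than
$\Delta$ with probability at most
$$
\varepsilon:=2\exp\Big(-\frac{c\,\sigma}{MRd}\Big)
\le2\exp\Big(-\frac c2\sqrt\beta\Big),\qquad c=c(s)>0 .
$$
This decays faster than every power of $M$.

Let $J_v$ be spanned by the elements of $\mathcal B_v$ with
$\xi_v\ge\bar\xi_v-\Delta$. Its codimension is at most $\varepsilon\dim Q$.
Because $\mathcal B_v$ is adapted to both weight functions,
$$
w_v\ge u_v+\bar\xi_v-\Delta\quad\text{on all of }J_v .
$$
By (\ref{jets}), the elements $f\in\mathcal B$ with $\chi(f)\le\bar\chi+\Delta$
span a space whose image in $Q'$ has dimension at least $\frac13\dim Q$. Their
vectors $(u_v(f))_v$ lie in $(2mM)^s\le M^{4s}$ cubes of side $d$. For one of
these cubes, $\prod_v[z_v,z_v+d]$, the corresponding elements span a space $U$
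whose image has dimension at least $\dim Q/(3M^{4s})$. The image of
$U\cap\bigcap_vJ_v$ then has dimension at least $\dim Q/(4M^{4s})$. On this
intersection $w_v\ge\tau_v:=z_v+\bar\xi_v-\Delta$. Finally,
$\sum_vz_v\ge md-\bar\chi-\Delta-sd$, so (\ref{means}) and (\ref{slope}) give
$$
\sum_v\tau_v\ge\sigma-(s+1)\Delta-sd\ge md/4-sd\ge md/5 .\qedhere
$$
\end{proof}

\begin{proof}[Proof of the Proposition]
We show that (\ref{gaps}) is impossible. The number of $M$-exceptional numbers
is then $O(mk\log B)=O(M^{3-1/(4s+8)}\log M)$, as required.

For each $v$ take the bases of differences adapted to $w_v$ in the spaces $E_i$.
Among the monomials in these forms, choose a family whose images are an adapted
basis of $Q$, with the same weights. Let $\mathcal V$ be the space of tuples
$\mathbf P=(P_v)_{v\in S}$ in which $P_v$ is a combination of the chosen
monomials of weight at least $\tau_v$, and all the $P_v$ have the same image in
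$Q$. We identify $\mathbf P$ with its vector of coefficients. The space
$\mathcal V$ is isomorphic to $Q_\tau$, and it is defined over a number field
$K'\supset K$ that does not depend on $d$.

The dual of $Q$ is spanned by the functionals $P\mapsto\partial^\alpha P(z)$ with
$|\alpha_i|\le\ell_i$, $z\in Z$ and $h(z_i)\le e(Z_i)+1$. So $\mathcal V$ is cut
out by at most $s\dim Q$ linear equations, each of Euclidean height at most
$$
\sum_id_i\,(e(Z_i)+1+\log4)+O(\log d)\le4md\eta .
$$
By Hadamard's inequality, $\mathcal V$ has height at most $4smd\eta\dim Q$. The
theorem of Bombieri and Vaaler \cite{bv} gives a basis over $K'$ whose heights
have sum at most the height of $\mathcal V$ plus $O_{K'}(\dim\mathcal V)$. By
Lemma \ref{lln}, at least $\dim Q/(4M^{4s})$ members of this basis have nonzero
image in $Q'$. For large $d$, one of them satisfies
$$
h(\mathbf P)\le M^{4s+3}d\eta\le d .
$$

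Let $|\alpha_i|\le\ell_i$ for all $i$. The number $\zeta=\partial^\alpha P_v(x)$
does not depend on $v$. Applied to one of the chosen monomials,
$\partial^\alpha$ gives a signed sum of at most $3^{\sum d_i}$ products, each
obtained by deleting $|\alpha_i|$ factors from the $i$th block for every $i$.
The deletion lowers the weight by at most $\sum_i\ell_iL_iM\le md/M$. At the
places of $K'$ above $v\in S$ we estimate $\zeta$ by using $P_v$ and (\ref{exc}).
At the other places the coordinates of $x$ are integral. If $\zeta\ne0$, the
product formula and $\sum d_i\le md\eta\le d$ give
$$
0\le h(\mathbf P)-\sum_v\tau_v+\frac{smd}M+O(d)
\le-\frac{md}5+\frac{smd}M+O(d),
$$
which is false for large $M$. Hence $\zeta=0$.

Fix $v$. The image of $P_v$ in $Q'$ is nonzero, so some $F=\partial^\alpha P_v$
with $|\alpha_i|\le\ell_i'$ does not vanish on $Z$. We have
$h(F)\le h(\mathbf P)+O(md\eta)\le Bd\eta$. All derivatives of $F$ of order at
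most $\ell_i-\ell_i'$ in the $i$th block vanish at $x$, and
$\ell_i-\ell_i'=d_i/M^6\ge mkd_i/B$. This contradicts Lemma \ref{zero}.
\end{proof}

\section{Proof of the theorems}

Let $q_1,\dots,q_r$, $r\ge4$, be multiplicatively independent $S$-units. For
$\bn\in\Z^r$ let $q^{\bn}$ be the product of their powers with exponent vector
$\bn$. Implied constants may now depend on $K$, $S$ and the $q_i$. We take
$M_0\ge2$ to be a power of $2$. Given $\xi\in K_S$, put for $a\in\OS$
$$
D(a)=-\sum_{v\in S}\log|\xi_v-a|_v,\qquad
\mathcal R(a)=\{\bn\in\Z^r:\ |q^{\bn}(\xi_v-a)|_v\le1\text{ for all }v\in S\}.
$$
The value $D(a)=\infty$ is allowed. For $\bn\in\mathcal R(a)$ the numbers
$-\log|q^{\bn}(\xi_v-a)|_v$ are nonnegative and have sum $D(a)$. The map
$\bn\mapsto(\log|q^{\bn}|_v)_v$ extends to an injective linear map on $\R^r$,
because the logarithmic image of the $S$-units is discrete and the kernel is
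torsion. Consequently
\begin{equation}\label{vol}
|\mathcal R(a)|\ll D(a)^r\qquad\text{if }D(a)\ge1 .
\end{equation}

\begin{lem}\label{count}
If $M\ge M_0$ and the power of two $L$ is not $M$-exceptional, then a cube of
side $ML$ meets $\mathcal R(a)$ for only $O(M)$ elements $a$ with $D(a)\ge L$.
\end{lem}

\begin{proof}
Divide the lattice points of the cube into $O(1)$ parts, on each of which every
$\log|q^{\bn}|_v$ varies by at most $ML/2$. Suppose that one part, containing
$\bn_0$ say, contains points $\bn_a\in\mathcal R(a)$ for $5sM$ such elements $a$.
Choose numbers $0\le u_{a,v}\le-\log|q^{\bn_a}(\xi_v-a)|_v$ with
$\sum_vu_{a,v}=L$, and put
$$
\lambda_{a,v}=L^{-1}\big(u_{a,v}+\log|q^{\bn_a-\bn_0}|_v\big).
$$
Then $|\lambda_{a,v}|\le M$, $\sum_v\lambda_{a,v}=1$ and
$|q^{\bn_0}(\xi_v-a)|_v\le\exp(-L\lambda_{a,v})$. So the numbers $q^{\bn_0}a$
satisfy (\ref{exc}), a contradiction.
\end{proof}

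\begin{lem}\label{cover}
There is a function $\phi$, with $\phi(T)\to0$ as $T\to\infty$, such that the
following holds uniformly in $\xi$. If $T$, $N$ and $1/t\ge M_0$ are powers of
$2$, then the sets $\mathcal R(a)$ with $T\le D(a)<tN$ cover a proportion at most
$\phi(T)+O(t^3)$ of $[0,N)^r\cap\Z^r$.
\end{lem}

\begin{proof}
For a power of two $L$, let $M_L$ be the least power of two $M\ge M_0$ for which
$L$ is $M$-exceptional, or $\infty$ if there is none. By the Proposition,
$$
\sum_LM_L^{-3}\ll\sum_{j\ge0}2^{-\theta j}<\infty .
$$
We may assume that $T$ is so large that $M_L>M_0$ for $L\ge T$. For $T\le L<tN$
apply Lemma \ref{count} with $M=\min(M_L/2,N/L)$. By (\ref{vol}), the sets with
$L\le D(a)<2L$ cover a proportion
$$
\ll\frac{ML^r}{(ML)^r}\le M^{-3}\ll M_L^{-3}+(L/N)^3 .
$$
It remains to sum over $L$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{th1} and \ref{th3}]
In the setting of Theorem \ref{th3}, let $\pi:K_S\to K_S/\OS$ be the projection
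and let $\mu$ be invariant. Write $\rho(y)=-\sum_v\log|y_v|_v$ and
$$
\Omega_T=\{y\in K_S\setminus\{0\}:\ |y_v|_v\le1\text{ for all }v,\
\rho(y)\ge T\}.
$$
We claim that $\mu(\pi\Omega_T)\le\phi(T)$. If $\pi(q^{\bn}\xi)=\pi(y)$ with
$y\in\Omega_T$, then $y=q^{\bn}(\xi-a)$ for some $a\in\OS$. Thus
$\bn\in\mathcal R(a)$ and $D(a)=\rho(y)$. Integrating Lemma \ref{cover} and
using invariance, we get
$$
\mu\big(\pi\{y\in\Omega_T:\rho(y)<tN\}\big)\le\phi(T)+O(t^3).
$$
Let $N\to\infty$ and then $t\to0$. This handles all $y$ with no zero coordinate.

The other nonzero $y$ are covered by countably many compact sets $Y$, on each of
which $y_v=0$ and $y_w\ne0$ for some fixed $v,w\in S$. Choose $i$ with
$|q_i|_w\ne1$. If $y,y'\in Y$ and $q_i^jy-y'\in\OS$, then this element is $0$,
since its $v$-coordinate is $0$. The $w$-coordinate now shows that $j$ is
bounded. By Poincar\'e's recurrence theorem $\mu(\pi Y)=0$. This proves the
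claim, and Theorem \ref{th3} follows with
$U=\pi\{y:|y_v|_v<e^{-T}\text{ for all }v\}$.

For Theorem \ref{th1} take $K=\Q$, and let $S$ consist of $\infty$ and the primes
dividing $q_1\cdots q_r$. The quotient of $K_S/\OS$ by $\prod_{p\in S}\Z_p$ is
$\T$, and the quotient map commutes with multiplication by the $q_i$. By the
Markov--Kakutani theorem, every invariant measure on $\T$ has an invariant lift.
The preimage of $\{0<\|x\|\le e^{-T}\}$ lies in $\pi\Omega_T$. Hence
$\omega(e^{-T})\le\phi(T)$.
\end{proof}

For Theorem \ref{th2} we need the following analogue of \cite[Theorem 3.3]{ka}.

\begin{lem}\label{single}
Let $q_1,\dots,q_4\ge2$ be pairwise coprime integers. There is $c>0$ such that,
for all large powers of two $N$, every real $x$ satisfies one of the following.
\begin{itemize}
\item[(i)] $\|q^{\bn}x\|\ge c$ for at least $cN^4$ lattice points
$\bn\in[0,N)^4$.
\item[(ii)] $|x-a|\le4^{-N}$ for a fraction $a$ whose denominator is at most
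$2^{N/2}$ and divides a power of $q_1q_2q_3q_4$.
\end{itemize}
\end{lem}

\begin{proof}
Take $K$ and $S$ as in the proof of Theorem \ref{th1}, and $\xi=(x,0,\dots,0)$.
Let $1/t$ be a large power of $2$. Choose $T$ with $\phi(T)\le t^2$, put
$c=\min(t^2,e^{-T})$, and suppose that (i) fails. If $\|q^{\bn}x\|<c$, label
$\bn$ by the fraction $a$ for which $q^{\bn}a$ is the integer nearest to
$q^{\bn}x$. Then $\bn\in\mathcal R(a)$ and $D(a)\ge T$. Call $\bn$ good if it has
a label with $D(a)\ge tN$. By Lemma \ref{cover}, all but $O(t^2N^4)$ points are
good. For large $N$ the number $tN$ is not $(1/t)$-exceptional, so by Lemma
\ref{count} the good points have only $O(1/t)$ different labels.

A step is a pair $\bn,\bn'$ in the box, where $\bn'$ is obtained by adding $tN$
to one coordinate of $\bn$. Suppose that its ends have given labels $a\ne a'$. By
coprimality there is a least vector $\mathbf g\ge0$ such that $q^{\mathbf g}a$
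and $q^{\mathbf g}a'$ are integers. We have $\mathbf g\le\bn'$ and
$$
q^{-\mathbf g}\le|a-a'|\le|x-a|+|x-a'|\le q^{-\bn}.
$$
Thus $q^{\bn'-\mathbf g}\le(\max q_i)^{tN}$, which leaves $O(t^4N^4)$
possibilities for the step. There are $O(t^{-2})$ pairs of labels of good
points. Hence all but $O(t^2N^4)$ steps join good points with the same label.

Fix $0<\vartheta\le1/2$ with $(q_1q_2q_3q_4)^\vartheta\le\sqrt2$. Take a path of
$2/t$ steps from $0$ to $(N/2,\dots,N/2)$, and consider its translates by the
lattice points of $[0,\vartheta N)^4$. Each step belongs to at most $2/t$
translates, so all but $O(tN^4)$ translates carry a constant label. If $t$ is
small in terms of $\vartheta$, there is such a translate, with label $a$ say. Its
first point bounds the denominator of $a$ by $2^{N/2}$, and its last point gives
$|x-a|\le4^{-N}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
We may assume that $r=5$. Apply Lemma \ref{single} to the five quadruples of
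generators, with a common $c$. Suppose that (ii) holds for all of them. The five
fractions coincide, since distinct ones differ by at least $2^{-N}$. By
coprimality their denominator is $1$, so $\|x\|\le4^{-N}$.

Let $\nu_N$ be the law of $q^{\bn}$ when the quadruple and $\bn\in[0,N)^4$ are
chosen uniformly. We have shown that
$$
\sum_j\nu_N\{n_j\}\,\|n_jx\|^2\ge c^3/5\qquad\text{whenever }\|x\|>4^{-N}.
$$
Integrate with respect to $\mu$ and let $N\to\infty$. The $\nu_N$-measure of every
finite set tends to $0$, so the theorem holds with $\kappa=c^3/5$.
\end{proof}

It remains to prove the Corollary. The upper bound is clear, and for the lower
bound it is enough to treat large powers of two $N$. Apply Lemma \ref{single} to
$2,3,5,7$ and $x=2^{-N}$. A fraction with denominator at most $2^{N/2}$ is at
distance at least $2^{-3N/2}$ from $x$, so (i) holds. If $u$ is a positive integer
and $\|2^{j-N}u\|\ge c$, then $u$ has a nonzero binary digit within $O(1)$ places
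of position $N-j$. Summing over $j$ and over the $N^3$ products $u$ of powers of
$3$, $5$ and $7$, we find $\gg N^4$ nonzero digits in all. \qed

\end{document}
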